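# A Bernstein–von Mises Theorem for High-Dimensional GLMs via Overlap Rigidity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Bayesian inference on finitely many coefficients of a generalized linear model (GLM) whose number of features is proportional to the sample size. The posterior does not contract in this regime, and under an i.i.d. prior its marginals depend on that prior even in the limit. We prove that this dependence disappears under hierarchical priors, such as a Dirichlet process prior on the distribution of the coefficients. For a deterministic signal, the marginal likelihood of the coefficients of interest is asymptotically Gaussian, and neither its center nor its precision depends on the prior. The center is a debiased posterior mean, and it yields confidence intervals with exact asymptotic coverage. No valid procedure has smaller worst-case length, even if it is told the link function and the other coefficients up to their order. The results allow non-Gaussian designs and unknown links, use no log-concavity, and hold for all but countably many aspect ratios. The main tool is a rigidity theorem: the Bayes-optimal overlap survives every perturbation of the model with sublinear relative entropy.

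## 1 Introduction

In a regular parametric model, the Bernstein–von Mises (BvM) theorem says three things [2]. The prior is forgotten, the posterior is approximately normal around an efficient estimator, and credible intervals are confidence intervals of minimal length. The classical argument breaks down when the number of features $p$ is proportional to the sample size $n$. The signal cannot be estimated consistently, and the maximum likelihood estimate (MLE) is biased or fails to exist [3]. Valid intervals can be built by correcting an M-estimator [3, 4, 5], but their length depends on the loss and the penalty, and these constructions do not say how short an interval can be.

Sáenz and Sur [1] described posterior marginals of GLMs in this regime. They take a Gaussian design and an i.i.d. strongly log-concave prior, and assume that a system of fixed point equations has a unique solution. They show that the marginals converge to Gaussian tilts of the prior, so the prior is not forgotten. They then ask four questions:

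- Which estimator should center a BvM theorem?
- Can the posterior produce valid confidence intervals?
- Which prior makes these intervals shortest?
- Can the Gaussian design be relaxed?

Bayesian asymptotics without consistency is also singled out as an open direction in [6, Section 4.3]. We answer the four questions by letting the prior learn the distribution of the coefficients. Our contributions are as follows.

1. **The prior washes out.** Let the empirical distribution of a deterministic signal converge to $\pi$. Under any hierarchical prior with $\pi$ in its support, posterior marginals converge to Gaussian tilts of $\pi$. With a diffuse prior on the coordinates of interest, they converge in total variation to a normal law (Theorem 1 and Corollary 1).
2. **The center is a debiased posterior mean.** It is asymptotically normal around the true coefficient, null or not. Its precision $\lambda$ is estimated by the squared norm of the posterior mean residual. One posterior gives an interval for every coordinate, and no fixed point equation has to be solved.
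3. **These priors are optimal.** We prove a matching lower bound over all procedures (Theorem 2). Thus $\lambda$, which we give explicitly, is the efficient Fisher information for a coefficient in the proportional regime.
4. **The results are universal and adaptive.** The design may have any i.i.d. sub-Gaussian entries. The intercept, the noise distribution and the link may be unknown, at no cost in length. After a vanishing random fraction of the sample is discarded, coverage is uniform over signals at every aspect ratio (Corollary 2).
5. **Overlap rigidity replaces log-concavity.** The posteriors here are neither log-concave nor correctly specified, so the usual routes to overlap concentration are closed. Proposition 2 provides another.

The closest results for a correctly specified i.i.d. prior are those of Barbier, Krzakala, Macris, Miolane and Zdeborová [7], who computed the mutual information and the optimal errors. Their formula is the one substantial result that we import. See [8] for decoupling of coordinates in correctly specified models. Misspecified priors have been treated under log-concavity [1, 9] or a log-Sobolev inequality [10]. Zou and Reeves [11] prove universality of posterior risks, rather than of posterior distributions. The power of particular tests in the proportional regime is computed in [12].

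The comparison with an oracle that knows the coefficients up to order goes back to Robbins [13]. Weinstein, Wallin, Yekutieli and Bogdan [14] proposed nonparametric hierarchical priors for GLMs in order to imitate this oracle. Ignatiadis and Kankanala [15] prove regret bounds for such priors in the Gaussian sequence model, and estimation of the prior in linear regression is studied in [16, 17, 18]. We know of no earlier BvM theorem for hierarchical priors in proportional GLMs.

Several ideas in the proofs are borrowed. The leave-one-out tilts are those of [1, 19, 20], and the prior mass argument is that of Schwartz [21]. Controlling a posterior by adding observations one at a time follows Montanari [22] and Reeves and Pfister [23]. Our estimator has the form of the effective observation in generalized approximate message passing [24].

Section 2 gives the setup and Section 3 the results. Section 4 outlines the proof, and Section 5 discusses limitations. Complete proofs are in the appendices.

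## 2 Formal Setup and Leave-one-Out Posteriors

Let $n/p\to\delta\in(0,\infty)$. We observe i.i.d. pairs $Z_i=(x_i,y_i)$ with
$$y_i\mid x_i\sim f_{\theta_\star}(\cdot\mid x_i\cdot\beta_\star),\qquad i\le n .$$
The design $X$ has rows $x_i\in\mathbb R^p$ and columns $X_j$. The parameter $\theta\in\Theta$ indexes the unknown features of the likelihood, and $\Theta$ may be a single point. Put $\ell_\theta(y,z)=\log f_\theta(y\mid z)$ and $s_\theta=\ell_\theta'$, where primes denote derivatives in $z$. Throughout, $W$ is an independent standard normal variable. We fix $M<\infty$ and write $\mathcal K=[-M,M]^p$ and $\operatorname{emp}(\beta)=p^{-1}\sum_j\mathrm{Dirac}(\beta_j)$. The coordinates of interest form a set $J=J(p)$ of fixed size $k$.

### 2.1 Assumptions on design, likelihood and signal

**Hypothesis 1.** For some constant $C$:

(i) The entries of $\sqrt p\,X$ are i.i.d. copies of a fixed sub-Gaussian variable $\xi$ with mean $0$ and variance $1$.

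(ii) $f_\theta(\cdot\mid z)$ is the density of $\varphi_\theta(z,e)+\sigma_\theta W$, where $e\sim\mathrm{Unif}[0,1]$, $\varphi_\theta(\cdot,e)$ is continuous almost everywhere, and $|\varphi_\theta(z,e)|\le C(1+|z|)$. Either $\sigma_\theta\in[1/C,C]$ for all $\theta$, or $\sigma_\theta=0$ for all $\theta$ and $\varphi_\theta$ takes values in a fixed finite subset of $\mathbb N$.

(iii) $\ell_\theta$ is continuous and is $\mathcal C^3$ in $z$, with
$$|\ell_\theta|\le C(1+y^2+z^2),\qquad |s_\theta|\le C(1+|y|+|z|),\qquad |\ell''_\theta|+|\ell'''_\theta|\le C.$$
The set $\Theta$ is compact for the metric $d(\theta,\theta')=\sup_{y,z}|\ell_\theta-\ell_{\theta'}|/(1+y^2+z^2)$.

(iv) There is a bounded $T$ such that $\bar T_\theta(z)=\mathbb E_\theta[T(y)\mid z]$ has a positive derivative for all $\theta$ and $z$.

(v) If $c>0$ and $f_\theta(\cdot\mid z)=f_{\theta'}(\cdot\mid cz)$ for all $z$, then $c=1$ and $\theta=\theta'$.

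Condition (v) fixes the scale of $\beta$, and follows from (iv) when $\Theta$ is a point. By (ii), $f_\theta$ is uniformly bounded. By (iii) and difference quotients, $\ell_\theta$, $s_\theta$ and $\ell''_\theta$ are jointly continuous in $(\theta,y,z)$.

**Hypothesis 2.** The sequence $(\theta_\star,\beta_\star)$ is deterministic. The coordinates of $\beta_\star$ outside $J$ lie in $[-M,M]$, and those in $J$ stay bounded. Moreover $\theta_\star\to\theta_0$ and $\operatorname{emp}(\beta_\star)\to\pi$ weakly, with $\rho:=\int b^2\,\pi(db)>0$.

The measure $\pi$ is otherwise arbitrary and may have atoms.

### 2.2 Priors and leave-one-out posteriors

A sequence of priors $\Pi$ on $\Theta\times\mathcal K$ is **thick** if it is invariant under permutations of the coordinates and, for every $\varepsilon>0$,
$$p^{-1}\log\Pi\big(d(\theta,\theta_0)<\varepsilon,\ W_2(\operatorname{emp}(\beta),\pi)<\varepsilon\big)\to0 .$$
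Here $W_2$ is the Wasserstein distance. We consider two kinds of priors.

**(P1) Hierarchical.** Draw $(\theta,G)\sim\Lambda$, where $G$ is a probability measure on $[-M,M]$, and then draw $\beta_1,\dots,\beta_p$ i.i.d. from $G$. The hyperprior $\Lambda$ is fixed and has $(\theta_0,\pi)$ in its weak support.

**(P2) Separate prior on the target.** Draw $\beta_J$ from a fixed compactly supported law $w$ on $\mathbb R^k$. Independently, draw $(\theta,\beta_{-J})$ from a thick prior.

Priors of type (P1) are thick by the law of large numbers. A Dirichlet process whose base measure has support $[-M,M]$ has full weak support [25]. Its product with a fully supported prior on $\Theta$ therefore satisfies (P1) for every $(\theta_0,\pi)$.

Another thick prior is the **orbit prior**, under which $\theta=\theta_\star$ and the coefficients are a uniformly random permutation of the true ones.

We write $\langle\cdot\rangle$ for the posterior expectation, $\langle\cdot\rangle_v$ for the posterior in the model without the variables in $J$, and $\langle\cdot\rangle_o$ for a posterior with one or two observations left out. For functions of posterior draws, convergence in probability refers to the joint law of the data and the draws.

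### 2.3 Auxiliary channel and effective information

Let $(\omega_t)$ be a standard Brownian motion, $z=\omega_\rho$, and $y\sim f_{\theta_0}(\cdot\mid z)$. For $q\in[0,\rho]$ define
$$I_{\rm out}(q)=I(z;y\mid\omega_q),\qquad F(q)=\mathbb E\Big[\big(\mathbb E[s_{\theta_0}(y,z)\mid \omega_q,y]\big)^2\Big].$$
With $B\sim\pi$, let $I_\pi(t)=I(B;\sqrt t\,B+W)$ and
$$\Phi_\delta(q)=\delta I_{\rm out}(q)+\sup_{t\ge0}\Big\{I_\pi(t)-\frac{t(\rho-q)}2\Big\},\qquad \mathcal I(\delta)=\min_{q\in[0,\rho]}\Phi_\delta(q).$$

We use the following result of [7] (Theorem 1 there, written in terms of mutual information). *Let $\beta\sim\pi^{\otimes p}$, and let $Z^m=(Z_1,\dots,Z_m)$ be generated from $(\theta_0,\beta)$ under Hypothesis 1(i)–(ii). If $m/p\to\delta'>0$, then*
$$p^{-1}I(\beta;Z^m)\to\mathcal I(\delta'). \tag{1}$$
It is stated in [7] for $\pi$ with at least two support points. For a point mass both sides vanish.

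**Hypothesis 3.** $\Phi_\delta$ has a unique minimizer $q_\star$.

For each $(\theta_0,\pi)$, this excludes at most countably many values of $\delta$ (Lemma 6). We define
$$\lambda=\delta F(q_\star)>0,\qquad \lambda_0=\delta F(\rho). \tag{2}$$
The number $\lambda_0$ is the Fisher information for one coefficient when all other parameters are known.

## 3 Main Results and Applications

### 3.1 Main results

From the posterior, form the mean residual $r\in\mathbb R^n$ and two estimates:
$$r_i=\langle s_\theta(y_i,x_i\cdot\beta)\rangle,\qquad \hat\lambda=\frac{|r|^2}{p},\qquad \hat\beta_j=\langle\beta_j\rangle+\frac{X_j\cdot r}{\hat\lambda}. \tag{3}$$
In a canonical GLM, $r$ is the response minus the posterior mean of the fitted values. For a probability measure $w$ on $\mathbb R^k$ and $u\in\mathbb R^k$, let
$$w^u(db)\propto e^{-\lambda|b-u|^2/2}\,w(db).$$

**Theorem 1.** *Assume Hypotheses 1–3, and let the prior be of type (P1) or (P2).*

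*(a) $\hat\lambda\to\lambda$ in probability, and $\hat\lambda^{1/2}(\hat\beta_J-\beta_{\star,J})\Rightarrow N(0,I_k)$. The estimators $\hat\beta_J$ obtained from any two such priors differ by $o_P(1)$.*

*(b) Under (P1), the bounded Lipschitz distance between the posterior law of $\beta_J$ and $(\pi^{\otimes k})^{\hat\beta_J}$ tends to $0$ in probability.*

*(c) Under (P2), the total variation distance between the posterior law of $\beta_J$ and $w^{\hat\beta_J}$ tends to $0$ in probability.*

The limit in (b) involves neither the hyperprior nor the law of $\xi$. It is the posterior that a statistician who knew $\pi$ would form after observing $\beta_{\star,J}$ in Gaussian noise of variance $1/\lambda$.

Let $c_\alpha$ be the $1-\alpha/2$ quantile of the standard normal law.

**Corollary 1.** *Assume Hypotheses 1–3.*

*(a) The interval $\hat\beta_j\pm c_\alpha\hat\lambda^{-1/2}$ has asymptotic coverage $1-\alpha$, and its length tends to $2c_\alpha/\sqrt\lambda$ in probability.*

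*(b) Under (P2), let $w$ be uniform on $[-K_p,K_p]^k$, with $K_p\to\infty$ slowly enough. Then the total variation distance between the posterior law of $\beta_J$ and $N(\hat\beta_J,\lambda^{-1}I_k)$ tends to $0$ in probability. Here $\hat\beta_J$ is computed from any fixed prior in Theorem 1.*

*(c) Under (P1), let $\beta_\star\in\mathcal K$ and let $\pi$ have no atoms. Then the fraction of coordinates covered by their equal-tailed $1-\alpha$ credible intervals tends to $1-\alpha$ in probability.*

We next show that $\lambda$ cannot be improved. Let $\mathbb P_{b,\varsigma}$ be the law of the data when $\theta=\theta_\star$, $\beta_J=b$, and $\beta_{-J}$ is $\beta_{\star,-J}$ rearranged by the permutation $\varsigma$. Let $\bar{\mathbb P}_b$ be its average over $\varsigma$.

**Theorem 2.** *Assume Hypotheses 1–3.*

*(a) There are statistics $\Delta$ such that, under $\bar{\mathbb P}_0$, we have $\Delta\Rightarrow N(0,\lambda I_k)$ and*
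$$\log\frac{d\bar{\mathbb P}_b}{d\bar{\mathbb P}_0}=b\cdot\Delta-\frac\lambda2|b|^2+o_P(1)\qquad\text{for every }b\in\mathbb R^k.$$

*(b) Let $k=1$. Let $\mathcal C_p$ be any confidence sets with $\liminf_p\min_\varsigma\mathbb P_{b,\varsigma}(b\in\mathcal C_p)\ge1-\alpha$ for every $b\in\mathbb R$. Then, for every sufficiently large $A\le\infty$,*
$$\lim_{K\to\infty}\liminf_{p\to\infty}\ \sup_{|b|\le K}\max_\varsigma\ \mathbb E_{b,\varsigma}\min(|\mathcal C_p|,A)\ \ge\ \frac{2c_\alpha}{\sqrt\lambda}.$$

The sets in (b) may use the value of $\theta_\star$ and the unordered list of nuisance coefficients. The interval of Corollary 1(a) uses neither, and attains the bound for every finite $A$ that is large enough. So every hierarchical prior with the truth in its support is an optimal prior in the sense asked for in [1].

By (a) and Hájek's convolution theorem [26, Theorem 3.11.2], $N(0,\lambda^{-1}I_k)$ is also the best limit law for a regular estimator of $\beta_J$.

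Hypothesis 3 is not needed for coverage if a few observations are discarded.

**Corollary 2.** *Assume Hypothesis 1 and fix $\rho_0>0$. Use a prior (P1) whose hyperprior has full support. Compute the interval of Corollary 1(a) from the first $\lfloor(1-\varepsilon\upsilon)n\rfloor$ observations, where $\varepsilon\in(0,1)$ and $\upsilon\sim\mathrm{Unif}[0,1]$ is independent of the data.*

*Then, for every $\delta>0$, its coverage tends to $1-\alpha$ uniformly over $j\le p$, $\theta_\star\in\Theta$ and $\beta_\star\in\mathcal K$ with $|\beta_\star|^2\ge\rho_0p$. This remains true if $\varepsilon=\varepsilon_p\to0$ slowly enough. In that case the length tends to $2c_\alpha/\sqrt\lambda$ whenever Hypotheses 2–3 hold.*

These results rest on the following description of the order parameters.

**Proposition 1.** *Assume Hypotheses 1–3, with $\beta_\star\in\mathcal K$, and let the prior be thick. Let $(\theta^0,\beta^0)=(\theta_\star,\beta_\star)$, and let $(\theta^1,\beta^1)$ and $(\theta^2,\beta^2)$ be independent posterior draws. Then, in probability,*
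$$(\theta^a,\operatorname{emp}(\beta^a))\to(\theta_0,\pi),\qquad p^{-1}\beta^a\cdot\beta^{a'}\to q_\star\quad(a\ne a').$$
*Moreover, any event of prior probability at most $e^{-cp}$, for fixed $c>0$, has posterior probability $o_P(1)$. The event may involve hyperparameters.*

Under (P1), we can compute $p^{-1}|\langle\beta\rangle|^2$ from Proposition 1 and also from Theorem 1(b). Comparing the two gives the fixed point equation
$$\rho-q_\star=\operatorname{mmse}_\pi(\lambda):=\mathbb E\operatorname{Var}(B\mid B+W/\sqrt\lambda).$$

### 3.2 Applications

**Example 1: Linear regression with unknown noise.** Let $y=z+\epsilon+\sigma W$. Here $\sigma$ is unknown in a compact subset of $(0,\infty)$, and $\epsilon$ has an unknown law on a fixed bounded interval. Up to a quadratic, $\ell_\theta$ is the cumulant generating function of a bounded variable, and Hypothesis 1 holds with $T=\arctan$. The likelihood need not be log-concave. If the true noise is $N(0,\sigma^2)$, then
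$$\lambda^{-1}=\frac{\sigma^2+\operatorname{mmse}_\pi(\lambda)}{\delta}.$$
Since $\operatorname{mmse}_\pi(\lambda)<1/\lambda$, for $\delta>1$ this is strictly below the least squares variance $\sigma^2/(\delta-1)$.

**Example 2: Logistic, probit and binomial regression.** These models satisfy Hypothesis 1 with $T(y)=y$, with or without an unknown intercept in a compact interval. By Theorem 2, intervals based on the corrected MLE [3, 4] cannot improve on those from (3). The latter also remain valid when the data are separable and the MLE does not exist.

**Example 3: Binary regression with an unknown link.** Let $\mathbb P(y=1\mid z)=(1+e^{-h(z)})^{-1}$. Let $h$ range over the functions with $h'(0)=1$, $1/C\le h'\le C$, $|h(0)|+|h''|+|h'''|\le C$, and $h'''$ $C$-Lipschitz. Hypothesis 1 holds, with compactness following from the Arzelà–Ascoli theorem. The intervals are asymptotically as short as if $h$ were known.

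## 4 Proof heuristics

Suppose that $\beta_{\star,J}=0$; contiguity will handle the general case. Then the matrix $U=X_J$, with rows $u_i$, is independent of $(y,X_{-J})$. Let $\eta$ collect all parameters and hyperparameters other than $\beta_J$, and let $\tilde z_i=x_{i,-J}\cdot\beta_{-J}$. Define
$$S_i=s_\theta(y_i,\tilde z_i),\qquad V=U^\top S,\qquad \Delta=\langle V\rangle_v,\qquad R_\eta(b)=\prod_{i\le n}\frac{f_\theta(y_i\mid\tilde z_i+u_i\cdot b)}{f_\theta(y_i\mid\tilde z_i)} . \tag{4}$$
The marginal likelihood of $\beta_J$ is proportional to $\langle R_\eta(b)\rangle_v$, and a Taylor expansion suggests $\log R_\eta(b)\approx b\cdot V-\lambda_0|b|^2/2$.

Suppose that $|S|^2/p\approx\lambda_0$, and that $S\cdot S'/p\approx\lambda$ for two posterior draws. Then $V$ is approximately $N(\Delta,(\lambda_0-\lambda)I_k)$ under $\langle\cdot\rangle_v$, so that
$$\langle R_\eta(b)\rangle_v\approx L(b):=e^{b\cdot\Delta-\lambda|b|^2/2}.$$

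Three numbers now matter: the curvature of $\log L$, the variance of $\Delta$, and the shift of $\Delta$ when $\beta_{\star,J}\neq0$. For a misspecified i.i.d. prior they differ in general, which accounts for the three constants in [1]. For a thick prior they coincide, because the truth and the posterior draws have the same overlaps.

The difficulty is to prove this for a deterministic signal. Let $\mathbb O$ be the **oracle model**, in which $\beta\sim\pi^{\otimes p}$ and the observations are generated from $(\theta_0,\beta)$. Call a sequence of joint laws $Q$ of $(\beta,Z^n)$ **near-oracle** if $\mathrm{KL}(Q\|\mathbb O)=o(p)$.

**Proposition 2 (rigidity).** *Under Hypotheses 1 and 3, with $\rho>0$, every near-oracle sequence satisfies*
$$p^{-1}\big|\mathbb E_Q[\beta\mid Z^n]\big|^2\to q_\star\qquad\text{in }Q\text{-probability}.$$

The reason is that a perturbation of entropy $o(p)$ cannot change the information curve (1), and the slope of that curve determines the overlap.

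Near-oracle laws are closed under mixtures and bounded tilts, and $|\cdot|^2$ is strictly convex. Hence any two near-oracle laws with the same data marginal have nearly the same conditional mean. Each also has a conditional covariance of operator norm $o(p)$. We show that a posterior draw and the randomly permuted true signal are both within $o(\sqrt p)$ of near-oracle vectors. This gives Proposition 1.

Leaving out observations transfers the conclusion to the scores.

**Proposition 3.** *In the setting of Proposition 1, let $S^a_i=s_{\theta^a}(y_i,x_i\cdot\beta^a)$. Then $S_1^a$ has bounded moments of all orders, and in probability*
$$\frac{S^a\cdot S^{a'}}p\to\lambda\ \ (a\ne a'),\qquad \frac{|S^a|^2}p\to\lambda_0,\qquad \frac1p\sum_{i\le n}\ell''_{\theta^a}(y_i,x_i\cdot\beta^a)\to-\lambda_0 .$$

Leaving out the variables in $J$ then justifies the expansion above. Let $\eta_\star$ be the true value of $(\theta,\beta_{-J})$, and let $V_\star$ be the corresponding value of $V$.

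**Proposition 4.** *In the setting of Theorem 1, let $\beta_{\star,J}=0$. Let $\mathbb B\subset\mathbb R^k$ be a fixed ball containing $[-M,M]^k$.*

*(a) Uniformly on $\mathbb B$, $\langle R_\eta\rangle_v-L$ and its gradient are $o_P(1)$. Also $\langle\sup_{\mathbb B}R_\eta^2\rangle_v=O_P(1)$.*

*(b) Under (P1), uniformly over 1-Lipschitz functions $\psi$ bounded by $1$,*
$$\Big\langle\int\psi R_\eta\,dG^{\otimes k}\Big\rangle_v=\int\psi L\,d\pi^{\otimes k}+o_P(1).$$
*The same holds with $\nabla R_\eta$ and $\nabla L$ in place of $R_\eta$ and $L$.*

*(c) Uniformly on $\mathbb B$, $\log R_{\eta_\star}(b)=b\cdot V_\star-\lambda_0|b|^2/2+o_P(1)$. Moreover*
$$(\Delta,V_\star)\Rightarrow N\left(0,\begin{pmatrix}\lambda&\lambda\\ \lambda&\lambda_0\end{pmatrix}\otimes I_k\right).$$

*(d) Changing the thick prior on $(\theta,\beta_{-J})$ changes $\Delta$ by $o_P(1)$.*

## 5 Discussion

The persistence of the prior found in [1] comes from fixing the distribution of the coefficients in advance. Once that distribution is learned, the three conclusions of the BvM theorem return, although the posterior still does not contract.

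Our results have limits. They give no rates of convergence. They require bounded coefficients, independent design entries and a log-likelihood of bounded curvature, which excludes Poisson regression. The prior must give mass to neighborhoods of the true likelihood and of $\pi$. In particular, we do not describe the marginals under a fixed misspecified i.i.d. prior that is not log-concave, where replica symmetry may break.

The results also say nothing about computing the posterior. For some models there are aspect ratios at which message passing does not reach $q_\star$ [7]. Whether the optimal length can be attained in polynomial time there is open.

## Appendix A. Proofs of the main results

We write $\vartheta=(\theta,\beta)$, $P_\vartheta$ for the law of one observation, and $P_\nu^m=\int P_\vartheta^{\otimes m}\nu(d\vartheta)$. Positive constants $C,c$ do not depend on $p$ or on $\vartheta\in\Theta\times\mathcal K$. Lemmas 2–6 are collected in Appendix D. We use freely that $\|X\|_{\rm op}$ and $|y|^2/p$ have bounded moments and are at most $C$ with probability tending to one.

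### A.1 Proof of Theorem 1

Suppose first that $\beta_{\star,J}=0$. Let $w_\eta$ be the conditional prior of $\beta_J$ given $\eta$. Under (P1) it is $G^{\otimes k}$, and we set $w_\infty=\pi^{\otimes k}$. Under (P2) we have $w_\eta=w$ and set $w_\infty=w$. Take $\mathbb B$ to contain the support of $w_\infty$. The posterior is
$$\langle\psi(\beta_J,\eta)\rangle=\frac{\langle\int\psi(b,\eta)R_\eta(b)\,w_\eta(db)\rangle_v}{\langle\int R_\eta(b)\,w_\eta(db)\rangle_v}. \tag{5}$$
By Proposition 4, the denominator is $\int L\,dw_\infty+o_P(1)$, which is bounded away from zero in probability. Proposition 4(a)–(b) then gives parts (b) and (c) of the theorem, with center $\Delta/\lambda$.

Next, $\nabla\log R_\eta(\beta_J)=U^\top(s_\theta(y_i,x_i\cdot\beta))_i$. So (5) and Proposition 4 give
$$U^\top r=\frac{\int\nabla L\,dw_\infty}{\int L\,dw_\infty}+o_P(1)=\Delta-\lambda\langle\beta_J\rangle+o_P(1). \tag{6}$$

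By (5) and Proposition 4(a), the posterior law of $\eta$ has a density with respect to $\langle\cdot\rangle_v$ whose $L^2$ norm is $O_P(1)$. Proposition 3 applies to $\langle\cdot\rangle_v$, as explained in Appendix B.2. Hence $S^1\cdot S^2/p\to\lambda$ also for two draws from the full posterior. With probability tending to one, $|S|^2\le Cp$ for all $\eta$, and therefore $|\langle S\rangle|^2/p\to\lambda$.

Since $\ell''$ is bounded, $|r-\langle S\rangle|\le C\|U\|_{\rm op}=O_P(1)$. Thus $\hat\lambda\to\lambda$, and (6) yields
$$\hat\beta_J=\Delta/\lambda+o_P(1). \tag{7}$$
So we may replace the center $\Delta/\lambda$ by $\hat\beta_J$. By Proposition 4(d), it does not depend on the prior, up to $o_P(1)$.

For general $\beta_{\star,J}$, pass to a subsequence along which $\beta_{\star,J}\to b_\star$. The likelihood ratio of the true law against the law with $\beta_J=0$ is $R_{\eta_\star}(\beta_{\star,J})$. By Proposition 4(c) and Le Cam's first lemma, the two laws are mutually contiguous, so all the $o_P(1)$ statements persist. By Le Cam's third lemma, $\Delta\Rightarrow N(\lambda b_\star,\lambda I_k)$ under the true law. Together with (7), this proves (a). ∎

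### A.2 Proof of Theorem 2

Use the orbit prior on $(\theta,\beta_{-J})$. Then $\langle R_\eta(b)\rangle_v=d\bar{\mathbb P}_b/d\bar{\mathbb P}_0$. The joint law of this ratio and $\Delta$ is the same under every $\mathbb P_{0,\varsigma}$. So (a) follows from Proposition 4.

For (b), draw $b$ from the uniform law $w$ on $[-K,K]$, and draw the data from $\bar{\mathbb P}_b$. Let $h$ be the posterior density of $b$. Let $h_0$ be the value of the $N(0,1/\lambda)$ density at $c_\alpha/\sqrt\lambda$. For $A\ge1/h_0$,
$$\int_{\mathcal C_p}h\le h_0\min(|\mathcal C_p|,A)+\int(h-h_0)_+ . \tag{8}$$
By Fatou's lemma, the expectation of the left side has limit inferior at least $1-\alpha$.

By Theorem 1, $h$ is $L^1$-close to the $N(\hat\beta_j,1/\lambda)$ density truncated to $[-K,K]$, and $\hat\beta_j-b$ is asymptotically $N(0,1/\lambda)$. The expected effect of the truncation vanishes as $p\to\infty$ and then $K\to\infty$. The map $h\mapsto\int(h-h_0)_+$ is 1-Lipschitz in $L^1$. For a normal density of variance $1/\lambda$, it equals $1-\alpha-2h_0c_\alpha/\sqrt\lambda$.

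Taking expectations in (8) bounds the average of $\mathbb E_{b,\varsigma}\min(|\mathcal C_p|,A)$ over $b$ and $\varsigma$ from below, as claimed. ∎

### A.3 Proofs of the corollaries

Corollary 1(a) is immediate from Theorem 1(a). For (b), apply Theorem 1(c) for each fixed $K$, note that $\hat\beta_J$ is tight, and choose $K_p$ by a diagonal argument.

For (c), Theorem 1 holds along every sequence $J(p)$, hence uniformly in $J$. For a uniformly random index $j$, we get $(\beta_{\star,j},\hat\beta_j)\Rightarrow(B,B+W/\sqrt\lambda)$. Two random indices give independent limits. The tilt $\pi^u$ is the conditional law of $B$ given $B+W/\sqrt\lambda=u$, and its distribution function is jointly continuous in $u$ and its argument. So the posterior distribution function of $\beta_j$, evaluated at $\beta_{\star,j}$, is asymptotically uniform, independently for the two indices. Chebyshev's inequality gives (c).

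For Corollary 2, take any sequence $(j,\theta_\star,\beta_\star)$ in the stated range. By compactness, pass to a subsequence along which Hypothesis 2 holds. For all but countably many values of $\upsilon$, Hypothesis 3 holds at the aspect ratio $(1-\varepsilon\upsilon)\delta$. Theorem 1 and bounded convergence show that the coverage tends to $1-\alpha$, which proves uniformity. A diagonal argument gives $\varepsilon_p\to0$. The aspect ratio then tends to $\delta$, so Theorem 1 gives the length. ∎

## Appendix B. Leave-one-out arguments

### B.1 Proof of Proposition 3: leaving observations out

*Tails.* Let $\langle\cdot\rangle_o$ omit the first observation, and let $\mathcal R=f_\theta(y_1\mid x_1\cdot\beta)/f_{\theta_\star}(y_1\mid x_1\cdot\beta_\star)$. Then
$$\langle\mathbb 1\{|x_1\cdot\beta|>t\}\rangle=\frac{\langle\mathbb 1\{|x_1\cdot\beta|>t\}\,\mathcal R\rangle_o}{\langle\mathcal R\rangle_o}.$$
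Integrating over $y_1$ first shows that the numerator has expectation at most $2e^{-ct^2}$. By Lemma 4(b), the denominator is below $e^{-ct^2/2}$ with probability at most $Ce^{-c't^2}$. So $x_1\cdot\beta^a$ is uniformly sub-Gaussian, and so is $S_1^a$.

*Empirical averages.* Let $g$ be a bounded continuous function of $(y,(\theta^a,z^a)_{a=0,1,2})$. Let $g_i$ be its value at $y=y_i$ and $z^a=x_i\cdot\beta^a$. Now let $\langle\cdot\rangle_o$ omit the first two observations, and let $\mu$ be the law of $(\theta,x_1\cdot\beta,x_2\cdot\beta)$ under $\langle\cdot\rangle_o$.

Apply Proposition 1 with $n-2$ observations. It shows that $|\langle\beta\rangle_o|^2/p$ and $\langle\beta\rangle_o\cdot\beta_\star/p$ both tend to $q_\star$. By Lemma 5 and Lindeberg's theorem, $(\mu,x_1\cdot\beta_\star,x_2\cdot\beta_\star)$ converges in distribution to
$$\big(\mathrm{Dirac}(\theta_0)\otimes N(\omega^{(1)},\rho-q_\star)\otimes N(\omega^{(2)},\rho-q_\star),\ z^{(1)},\ z^{(2)}\big).$$
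Here the pairs $(\omega^{(i)},z^{(i)})$ are independent copies of $(\omega_{q_\star},\omega_\rho)$. The responses $y_1,y_2$ converge jointly with these, because $f_\theta(\cdot\mid z)$ is continuous in total variation.

The full posterior reweights $\mu$ by $f_\theta(y_1\mid\cdot)f_\theta(y_2\mid\cdot)$, which is bounded, positive and continuous. So $\langle g_1\rangle$ and $\langle g_1g_2\rangle$ are bounded continuous functions of the converging variables. In the limit the weight factorizes, and therefore
$$\mathbb E\langle g_1\rangle\to\bar g,\qquad \mathbb E\langle g_1g_2\rangle\to\bar g^{\,2}.$$
Here $\bar g$ is the mean of $g$ when $\theta^a=\theta_0$, $(\omega_{q_\star},y)$ is as in Section 2.3, and $z^0,z^1,z^2$ are conditionally i.i.d. from the law of $\omega_\rho$ given $(\omega_{q_\star},y)$.

The observations are exchangeable, so $n^{-1}\sum_ig_i\to\bar g$ in $L^2$. By the tail bound and truncation, convergence in probability extends to continuous $g$ of polynomial growth. For $g=s_{\theta^a}(y,z^a)s_{\theta^{a'}}(y,z^{a'})$, we get $\bar g=F(q_\star)$ if $a\ne a'$ and $\bar g=F(\rho)$ if $a=a'$. For $g=\ell''_{\theta^a}(y,z^a)$, we get $\bar g=-F(\rho)$ by Lemma 4(a). ∎

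### B.2 Proof of Proposition 4: leaving variables out

Since $\beta_{\star,J}=0$, the data $(y,X_{-J})$ follow our model in dimension $p-k$, once the coefficients are multiplied by $\sqrt{(p-k)/p}$. This rescaling preserves Hypothesis 2 and thickness. So Propositions 1 and 3 apply to $\langle\cdot\rangle_v$. The fourth moment bound in Proposition 3 gives $\max_i|S_i|/\sqrt p\to0$ in probability.

*Expansion.* Under $\langle\cdot\rangle_v$, the parameter $\eta$ is independent of $U$. Given $(\eta,y,X_{-J})$, the matrix $\sum_i\ell''_\theta(y_i,\tilde z_i)u_iu_i^\top$ has entries of variance $O(1/p)$, and its mean tends to $-\lambda_0I_k$. Also $\sum_i|u_i|^3\to0$. By Taylor's theorem, uniformly on $\mathbb B$,
$$\log R_\eta(b)=b\cdot V-\tfrac{\lambda_0}2|b|^2+o_P(1),\qquad \nabla\log R_\eta(b)=V-\lambda_0b+o_P(1). \tag{9}$$
The same holds at $\eta_\star$. Lindeberg's theorem, applied to the coefficient vectors $\langle S\rangle_v/\sqrt p$ and $S(\eta_\star)/\sqrt p$, now gives (c).

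*Integration.* Work on the event $\{\|X_{-J}\|_{\rm op}\le C,\ |y|^2\le Cp\}$, on which $|S|^2\le Cp$ for every $\eta$. We have
$$\sup_{\mathbb B}\,(R_\eta+|\nabla R_\eta|)\le C\exp\big(C|V|+C\|U\|_F^2\big).$$
Given $S$, the vector $V$ is uniformly sub-Gaussian. So for large $p$, any fixed moment of the right side over $U$ is bounded uniformly in $\eta$. This proves the second claim of (a). With (9), it also gives
$$\Big\langle\sup_{\mathbb B}\big(|R_\eta-\tilde R|+|\nabla R_\eta-\nabla\tilde R|\big)\Big\rangle_v\to0,\qquad \tilde R(b):=e^{b\cdot V-\lambda_0|b|^2/2},$$
in probability.

By Lemma 5, the law of $V-\Delta$ under $\langle\cdot\rangle_v$ converges weakly in probability to $N(0,(\lambda_0-\lambda)I_k)$. Its exponential moments are $O_P(1)$. Hence $\langle\tilde R(b)\rangle_v=L(b)+o_P(1)$, and likewise for the gradient. The convergence is uniform on $\mathbb B$, because the first two derivatives of $\tilde R$ are bounded there by $Ce^{C|V|}$. This proves (a).

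*The mixing measure.* Under (P1), the event $W_2(G,\operatorname{emp}(\beta_{-J}))>\varepsilon$ has exponentially small prior probability, by the Dvoretzky–Kiefer–Wolfowitz inequality. Proposition 1 then gives $G\to\pi$ under $\langle\cdot\rangle_v$. For $\psi$ as in (b),
$$\Big|\int\psi\tilde R\,d(G^{\otimes k}-\pi^{\otimes k})\Big|\le Ce^{C|V|}\,W_2(G,\pi),$$
and the same bound holds for $\nabla\tilde R$. The Cauchy–Schwarz inequality and (a) give (b).

*Change of prior.* Let $\bar S$ and $\bar S^{\rm orb}$ be the values of $\langle S\rangle_v$ under a thick prior and under the orbit prior. Randomly permuting $\beta_{\star,-J}$ does not change the law of $|\bar S-\bar S^{\rm orb}|$. After this permutation, $\bar S^{\rm orb}=\mathbb E[S(\eta_\star)\mid y,X_{-J}]$. So Proposition 3 gives
$$\frac1p\mathbb E|\bar S-\bar S^{\rm orb}|^2=\frac1p\mathbb E\big[|\bar S|^2+|\bar S^{\rm orb}|^2-2\bar S\cdot S(\eta_\star)\big]\to\lambda+\lambda-2\lambda=0 .$$
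Since $U$ is independent of both vectors, (d) follows. ∎

## Appendix C. Concentration of the overlaps

### C.1 Proof of Proposition 2

In this subsection $\theta=\theta_0$, and we write $P_\beta$ for $P_\vartheta$.

Near-oracle laws are closed under mixtures, by convexity of relative entropy. They are also closed under bounded tilts: if $dQ'/dQ\le A$, then
$$\mathrm{KL}(Q'\|\mathbb O)\le\log A+A\big(\mathrm{KL}(Q\|\mathbb O)+1\big). \tag{10}$$

Extend $Q$ to $N=\lceil2\delta p\rceil$ observations by drawing the new ones independently from $P_\beta$. This does not change $\mathrm{KL}(Q\|\mathbb O)$. Expectations below are under $Q$ unless marked otherwise.

Let $\nu_l$ be the conditional law of $\beta$ given $Z^l$. Let $\bar\beta_l$ be its mean and $\gamma_l$ the operator norm of its covariance, and put $q_l=\min(|\bar\beta_l|^2/p,\rho)$. By the chain rule,
$$e_l:=\mathbb E\,\mathrm{KL}\big(Q(Z_{l+1}\in\cdot\mid\beta,Z^l)\,\|\,P_\beta\big)\qquad\text{satisfies}\qquad\sum_{l<N}e_l=o(p). \tag{11}$$
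Under $\mathbb O$, deviations of $\operatorname{emp}(\beta)$ from $\pi$ have exponentially small probability. By Lemma 2, $\operatorname{emp}(\beta)\to\pi$ under $Q$ as well. In particular $\mathbb E\big||\beta|^2/p-\rho\big|\to0$.

**Step 1: the total information is unchanged.** Let $\iota_m(\beta)=\log(dP_\beta^m/d\mathbb O)(Z^m)$, where $\mathbb O$ here denotes the oracle law of $Z^m$. We claim that
$$\mathbb E\,\iota_m(\beta)=p\,\mathcal I(\delta')+o(p)\qquad\text{if }m\le N\text{ and }m/p\to\delta'>0. \tag{12}$$

Deleting $Z_i$ changes $\iota_m(\beta)$ by $\log(dP_\beta/dP_\nu)(Z_i)$, where $\nu$ is the oracle posterior given the other observations. By Lemmas 3 and 4(b), $\iota_m(\beta)$ satisfies the assumption of Lemma 2 under $P_\beta^m$. Let $K_m(\beta)$ be its mean under $P^m_\beta$. Applying Lemma 2 conditionally on $\beta$ gives $\mathbb E\,\iota_m(\beta)=\mathbb EK_m(\beta)+o(p)$.

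Next,
$$K_m(\beta')-K_m(\beta)=\mathrm{KL}(P_{\beta'}^m\|P_\beta^m)+(\mathbb E_{\beta'}-\mathbb E_\beta)\,\iota_m(\beta).$$
By Lemmas 2 and 4(a), this is at most $C\sqrt p\,|\beta-\beta'|$ in absolute value. The function $K_m$ is symmetric in the coordinates, so $K_m/p$ is Lipschitz in $\operatorname{emp}(\beta)$ for $W_2$. Hence $\mathbb EK_m(\beta)=\mathbb E_{\mathbb O}K_m(\beta)+o(p)$. Since $\mathbb E_{\mathbb O}K_m(\beta)=I(\beta;Z^m)$, formula (1) gives (12).

**Step 2: the covariance is small at most times.** We claim that
$$\frac1N\sum_{l<N}\mathbb E\,\frac{\gamma_l}p\to0. \tag{13}$$
Let $u=u(Z^l)$ be a top unit eigenvector of the covariance of $\nu_l$. Put
$$A_l=u\cdot(\beta-\bar\beta_l)/\sqrt p,\qquad g_l=\sqrt p\;T(y_{l+1})\,x_{l+1}\cdot u .$$
Then $|A_l|\le2M$, and $g_l$ is uniformly sub-Gaussian when $Z_{l+1}\sim P_\beta$. By Lemma 4(c), its mean is then $\kappa_{\theta_0}(|\beta|^2/p)\,u\cdot\beta/\sqrt p+O(p^{-1/2})$. Apply Lemma 2 to $g_l$ and $g_l^2$, conditionally on $(\beta,Z^l)$. Uniformly in $l$,
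$$\mathbb E[A_lg_l]=\kappa_{\theta_0}(\rho)\,\mathbb E\gamma_l/p+O(\sqrt{e_l}+e_l)+o(1),\qquad \mathbb Eg_l^2\le C(1+e_l).$$

On the other hand, conditioning on $Z^{l+1}$ gives $\mathbb E[A_lg_l]=\mathbb E[g_l\,u\cdot(\bar\beta_{l+1}-\bar\beta_l)]/\sqrt p$. The sequence $\bar\beta_l$ is a martingale, so $\sum_l\mathbb E|\bar\beta_{l+1}-\bar\beta_l|^2\le M^2p$. By the Cauchy–Schwarz inequality and (11), the average of $\mathbb E[A_lg_l]$ over $l$ is $O(N^{-1/2})$. Since $\kappa_{\theta_0}(\rho)>0$, (13) follows.

**Step 3: the information increments.** Let $\mathbb O_l$ and $Q_l$ be the conditional laws of $Z_{l+1}$ given $Z^l$ under $\mathbb O$ and $Q$. Put
$$a_l=\mathbb E\log\frac{dP_\beta}{dP_{\nu_l}}(Z_{l+1}),\qquad b_l=\mathbb E\log\frac{dP_\beta}{d\mathbb O_l}(Z_{l+1}).$$
Then $\sum_{l<m}b_l=\mathbb E\,\iota_m(\beta)$, and
$$a_l-b_l=\mathbb E\,\mathrm{KL}(Q_l\|P_{\nu_l})-\mathbb E\,\mathrm{KL}(Q_l\|\mathbb O_l).$$
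The first term is at most $e_l$, by convexity. The second terms sum to at most $\mathrm{KL}(Q\|\mathbb O)$. Thus $\sum_l|a_l-b_l|=o(p)$. Moreover, by Lemmas 2 and 4(b),
$$a_l=\mathbb E\,\Gamma(\nu_l)+O(\sqrt{e_l}+e_l),\qquad \Gamma(\nu):=\int\mathrm{KL}(P_\beta\|P_\nu)\,\nu(d\beta)\le C .$$

Consider any deterministic sequence of laws $\nu$ on $\mathcal K$ with covariance of operator norm $o(p)$. Suppose that $|\beta|^2/p\to\rho$ under $\nu$, and that the mean $\bar\beta$ satisfies $|\bar\beta|^2/p\to q$. We claim that $\Gamma(\nu)\to I_{\rm out}(q)$. Indeed,
$$\Gamma(\nu)=\mathbb E\Big[\ell_{\theta_0}(y,z)-\log\int f_{\theta_0}(y\mid z')\,\mu(dz')\Big],$$
where $\mu$ is the law of $x\cdot\beta$ given $x$, $z\sim\mu$ and $y\sim f_{\theta_0}(\cdot\mid z)$. Two draws from $\nu$ have overlap tending to $q$. So by Lemma 5 and Lindeberg's theorem, $\mu$ converges in distribution to $N(\omega_q,\rho-q)$. The integrand is continuous in $(\mu,z,y)$, and uniformly integrable by Lemma 4(b). This proves the claim.

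By a subsequence argument, $\Gamma(\nu_l)-I_{\rm out}(q_l)$ is therefore small whenever $1/p$, $\gamma_l/p$ and $\int\big||\beta|^2/p-\rho\big|\,d\nu_l$ are small. With (13), this gives $\sum_l|b_l-\mathbb EI_{\rm out}(q_l)|=o(p)$. By (12), whenever $m_1/p\to\delta_1$ and $m_2/p\to\delta_2$ with $0<\delta_1<\delta_2<2\delta$,
$$\frac1{m_2-m_1}\sum_{m_1\le l<m_2}\mathbb E\,I_{\rm out}(q_l)\to\frac{\mathcal I(\delta_2)-\mathcal I(\delta_1)}{\delta_2-\delta_1}. \tag{14}$$

**Step 4: passing to time $n$.** By Lemma 6, $I_{\rm out}$ is concave, Lipschitz and strictly decreasing, and $\mathcal I'(\delta)=I_{\rm out}(q_\star)$.

For $l\ge n$, the martingale property gives $\mathbb Eq_l\ge\mathbb Eq_n-o(1)$ uniformly in $l$. The error comes from the truncation at $\rho$ and is at most $\mathbb E(|\beta|^2/p-\rho)_+$. By Jensen's inequality, $\mathbb EI_{\rm out}(q_l)\le I_{\rm out}(\mathbb Eq_n)+o(1)$. Use (14) with $m_1=n$, and let $\delta_2\downarrow\delta$. We obtain $\limsup\mathbb Eq_n\le q_\star$.

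Suppose that $Q(q_n>q_\star+\varepsilon)\ge\varepsilon$ along a subsequence. Conditioning on this event does not change $\bar\beta_n$, and gives a near-oracle law by (10). This contradicts the bound just proved. Hence
$$q_n\le q_\star+o_P(1). \tag{15}$$

For $l<n$, we have $|\bar\beta_n|^2\ge|\bar\beta_l|^2+2\bar\beta_l\cdot(\bar\beta_n-\bar\beta_l)$. Also
$$\mathbb E|\bar\beta_l\cdot(\bar\beta_n-\bar\beta_l)|\le\mathbb E|\bar\beta_l\cdot(\beta-\bar\beta_l)|\le M(p\,\mathbb E\gamma_l)^{1/2}.$$
So $\mathbb EI_{\rm out}(q_n)\le\mathbb EI_{\rm out}(q_l)+C(\mathbb E\gamma_l/p)^{1/2}$. Average over $l$, use (13) and (14) with $m_2=n$, and let $\delta_1\uparrow\delta$. We obtain $\limsup\mathbb EI_{\rm out}(q_n)\le I_{\rm out}(q_\star)$.

With (15) and strict monotonicity, this forces $q_n\to q_\star$ in probability. Finally, $|\bar\beta_n|^2/p-q_n\to0$ in $L^1$. ∎

### C.2 Identification of the likelihood and of $\pi$

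**Lemma 1.** *Let $\vartheta\in\Theta\times\mathcal K$ be random and jointly distributed with $Z^n$. Suppose that $Z^n$ has the law generated by a random permutation of $\beta_\star\in\mathcal K$ and by $\theta_\star$, and that*
$$\mathbb E\,\mathrm{KL}\big(\mathrm{Law}(Z^n\mid\vartheta)\,\|\,P_\vartheta^n\big)=o(p). \tag{16}$$
*Then $(\theta,\operatorname{emp}(\beta))\to(\theta_0,\pi)$ in probability.*

*Proof.* Let $v=\sum_{i\le n/2}T(y_i)x_i$ and $\tilde v=(\tanh v_j)_j$. For $\phi$ bounded with two bounded derivatives and $h$ bounded and continuous, consider the statistics
$$A_\phi=\frac1p\sum_j\phi(v_j),\qquad A_{h,\phi}=\frac2n\sum_{i>n/2}h(y_i)\,\phi(x_i\cdot\tilde v).$$
We first find their behavior under $P^n_\vartheta$, uniformly over deterministic $\vartheta$.

Let $B\sim\tau=\operatorname{emp}(\beta)$, let $z\sim N(0,\mathbb EB^2)$ and $y\sim f_\theta(\cdot\mid z)$, and put
$$a=\tfrac\delta2\,\kappa_\theta(\mathbb EB^2)>0,\qquad \zeta^2=\tfrac\delta2\,\mathbb E\,T(y)^2 .$$
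Each $v_j$ is a sum of i.i.d. terms. By Lemma 4(c) and the central limit theorem, $\mathbb E\phi(v_j)=\mathbb E\phi(a\beta_j+\zeta W)+o(1)$.

Let $(c_j)$ be bounded constants. Deleting observation $i$ changes $\sum_jc_j\phi(v_j)$ by at most $C|x_i\cdot u|+C|x_i|^2$, where $u$ has bounded entries and depends only on the other observations. So Lemma 3 applies. Except with exponentially small probability, $A_\phi$ is within any given $\varepsilon$ of
$$\mathbb E\,\phi(aB+\zeta W). \tag{17}$$
In the same sense, $\beta\cdot\tilde v/p$ is close to $\mathbb E[B\tanh(aB+\zeta W)]$, and $|\tilde v|^2/p$ is close to $\mathbb E\tanh^2(aB+\zeta W)$.

Now condition on the first half of the sample. By Hoeffding's inequality and the bivariate central limit theorem, $A_{h,\phi}$ is close, in the same sense, to
$$\mathbb E\,h(y)\phi(Y). \tag{18}$$
Here $(z,Y)$ is centered Gaussian, with $\operatorname{Cov}(z,Y)=\mathbb E[B\tanh(aB+\zeta W)]$ and $\operatorname{Var}Y=\mathbb E\tanh^2(aB+\zeta W)$. Given $(z,Y)$, the response $y$ has law $f_\theta(\cdot\mid z)$.

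The quantities (17) and (18) are continuous functions of $(\theta,\tau)$. By (16) and Lemma 2, the statistics are within $o_P(1)$ of their values at the random point $(\theta,\operatorname{emp}(\beta))$. They also converge to their values at $(\theta_0,\pi)$. By compactness, it remains to show that (17) and (18) determine $(\theta_0,\pi)$. Countably many $\phi$ and $h$ suffice to determine the laws involved.

Suppose that $(\theta,\tau)$ gives the same values as $(\theta_0,\pi)$, whose constants we call $a_0$ and $\zeta_0$. By (17), the law of $aB+\zeta W$ is the same for both. Since $B$ is bounded, the growth of the moment generating function gives $\zeta=\zeta_0$. Characteristic functions then show that $aB$ has the same law for both.

It follows that the Gaussian pair $(az,Y)$ has the same law for both. Its covariance $\mathbb E[aB\tanh(aB+\zeta W)]$ is positive, because $\rho>0$. So by (18), the bounded continuous functions $t\mapsto\mathbb E_\theta[h(y)\mid z=t/a]$ and $t\mapsto\mathbb E_{\theta_0}[h(y)\mid z=t/a_0]$ have the same convolution with a Gaussian law. They are therefore equal. Hypothesis 1(v) gives $a=a_0$ and $\theta=\theta_0$, and hence $\tau=\pi$. ∎

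### C.3 Proof of Proposition 1

The design and the prior are exchangeable, and the conclusions do not depend on the order of the coordinates. So we may take $\beta^0$ to be a uniformly random permutation of $\beta_\star$. The data then have law $P^n_{\rm orb}$, the mixture under the orbit prior, and each $\beta^a$ is exchangeable.

*The posterior draws satisfy (16).* Let $\Pi_\varepsilon$ be $\Pi$ conditioned on the neighborhood in the definition of thickness. Then $P_\Pi^n\ge e^{-o(p)}P_{\Pi_\varepsilon}^n$. Couple $\Pi_\varepsilon$ with the orbit prior by sorting both vectors and applying a common random permutation. Convexity and Lemma 4(a) give $\mathrm{KL}(P^n_{\rm orb}\|P^n_{\Pi_\varepsilon})\le C\varepsilon p$ for $\varepsilon\le1$ and large $p$. Hence
$$\mathrm{KL}(P^n_{\rm orb}\|P^n_\Pi)=o(p).$$

The law of $(\vartheta^1,Z^n)$ and the Bayesian joint law under $\Pi$ have the same conditional distribution of the parameter given the data. So their relative entropy is also $o(p)$, and this remains true when hyperparameters are included. Lemma 2 gives the last claim of the proposition. The chain rule gives (16) for $\vartheta^1$ and $\vartheta^2$, and (16) is trivial for $\vartheta^0$. Lemma 1 now shows that $(\theta^a,\operatorname{emp}(\beta^a))\to(\theta_0,\pi)$.

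*Coupling to the oracle.* For each $a$, draw a fresh i.i.d. sample of size $p$ from $\pi$. Arrange it in the same order as the coordinates of $\beta^a$, breaking ties at random, and call the result $\tilde\beta^a$. Since $\beta^a$ is exchangeable, $\tilde\beta^a\sim\pi^{\otimes p}$. Moreover $\mathbb E|\tilde\beta^a-\beta^a|^2=o(p)$, and $\tilde\beta^a$ is conditionally independent of the data given $\vartheta^a$. By convexity and (16),
$$\mathrm{KL}\big(\mathrm{Law}(\tilde\beta^a,Z^n)\,\|\,\mathbb O\big)\le o(p)+\mathbb E\log\frac{dP^n_{\vartheta^a}}{dP^n_{(\theta_0,\tilde\beta^a)}}(Z^n).$$
By Hypothesis 1(iii), the logarithm is at most
$$C\big(p+|y|^2+p\|X\|_{\rm op}^2\big)\Big(d(\theta^a,\theta_0)+\frac{|\beta^a-\tilde\beta^a|}{\sqrt p}\Big),$$
whose expectation is $o(p)$. So the three laws $Q^a=\mathrm{Law}(\tilde\beta^a,Z^n)$ are near-oracle, and they have the same data marginal.

*Strict convexity.* Let $m^a$ and $\Sigma^a$ be the conditional mean and covariance of $\tilde\beta^a$ given the data. Apply Proposition 2 to $Q^a$, to $Q^{a'}$ and to their equal mixture. The squared norms of $m^a$, $m^{a'}$ and $(m^a+m^{a'})/2$, divided by $p$, all tend to $q_\star$. Hence $m^a\cdot m^{a'}/p\to q_\star$.

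Let $u$ be a top unit eigenvector of $\Sigma^a$. Tilt $Q^a$ by the two densities
$$1\pm\frac{u\cdot(\tilde\beta^a-m^a)}{2M\sqrt p}\in[0,2].$$
Both tilts are near-oracle by (10), and they preserve the data marginal. Their conditional means are $m^a\pm\|\Sigma^a\|_{\rm op}\,u/(2M\sqrt p)$. Apply Proposition 2 to both and average the squared norms. This gives $\|\Sigma^a\|_{\rm op}/p\to0$ in probability, and also in $L^1$, since the ratio is bounded.

Finally, $\tilde\beta^a$ and $\tilde\beta^{a'}$ are conditionally independent given the data. So
$$\mathbb E\big(\tilde\beta^a\cdot\tilde\beta^{a'}-m^a\cdot m^{a'}\big)^2\le Cp\,\mathbb E\big(\|\Sigma^a\|_{\rm op}+\|\Sigma^{a'}\|_{\rm op}\big)=o(p^2).$$
Therefore $\beta^a\cdot\beta^{a'}/p\to q_\star$. ∎

## Appendix D. Auxiliary estimates

**Lemma 2.** *Let $\mathsf k=\mathrm{KL}(Q\|P)$. For any event $E$,*
$$Q(E)\le\frac{\mathsf k+\log2}{\log(1/P(E))}.$$
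*If $\mathbb E_Pe^{t(H-\mathbb E_PH)}\le e^{Cmt^2}$ for $|t|\le c$, then $|\mathbb E_QH-\mathbb E_PH|\le C'(\sqrt{m\mathsf k}+\mathsf k)$.*

*Proof.* Use the inequality $\mathbb E_Qg\le\mathsf k+\log\mathbb E_Pe^g$. For the first claim take $g=\mathbb 1_E\log(1/P(E))$. For the second take $g=\pm t(H-\mathbb E_PH)$ with $t=\min(c,\sqrt{\mathsf k/m})$. ∎

**Lemma 3.** *Let $H$ be a function of independent variables $Z_1,\dots,Z_m$. Suppose that for each $i$ there is a function $H_i$ of $Z_{-i}$ with $\mathbb E[e^{c|H-H_i|}\mid Z_{-i}]\le C$. Then $\mathbb Ee^{t(H-\mathbb EH)}\le e^{C'mt^2}$ for $|t|\le c'$.*

*Proof.* The $i$-th Doob martingale increment of $H$ equals $\mathbb E[H-H_i\mid Z^i]-\mathbb E[H-H_i\mid Z^{i-1}]$. By Jensen's inequality, it is uniformly sub-exponential given $Z^{i-1}$. It is centered, so its conditional moment generating function is at most $e^{C't^2}$ for $|t|\le c'$. Multiply these bounds. ∎

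**Lemma 4.** *The following hold uniformly over $\vartheta,\vartheta'\in\Theta\times\mathcal K$.*

*(a) $\mathbb E_\theta[s_\theta\mid z]=0$ and $\mathbb E_\theta[s_\theta^2+\ell_\theta''\mid z]=0$. Also*
$$\mathrm{KL}(P_\vartheta\|P_{\vartheta'})\le C\big(d(\theta,\theta')+|\beta-\beta'|^2/p\big).$$

*(b) For every probability measure $\nu$ on $\Theta\times\mathcal K$, $\ \mathbb E_\vartheta\exp\big(c|\log(dP_\vartheta/dP_\nu)|\big)\le C$.*

*(c) Let $\kappa_\theta(t)=\mathbb E\bar T_\theta'(\sqrt t\,W)>0$ and $\xi_j=\sqrt p\,x_j$. Then*
$$\mathbb E_\vartheta[T(y)\xi_j]=\kappa_\theta(|\beta|^2/p)\frac{\beta_j}{\sqrt p}+O(1/p),\qquad \mathbb E_\vartheta[T(y)^2\xi_j^2]=\mathbb E_\vartheta T(y)^2+O(p^{-1/2}).$$

*Proof.* (a) We have $f_\theta(y\mid z+t)/f_\theta(y\mid z)\le e^{|ts_\theta|+Ct^2}$, and $s_\theta$ is sub-Gaussian given $z$. So we may differentiate twice under the integral sign, which gives the two identities. The bound follows from a second-order Taylor expansion in $z$ and the definition of $d$.

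(b) The negative part is controlled by $\mathbb E_\vartheta[dP_\nu/dP_\vartheta]=1$. For the positive part, Jensen's inequality gives
$$\log\frac{dP_\vartheta}{dP_\nu}\le C\int\big(1+y^2+(x\cdot\beta)^2+(x\cdot\beta')^2\big)\,\nu(d\vartheta').$$
The variables $y$, $x\cdot\beta$ and $x\cdot\beta'$ are uniformly sub-Gaussian. A second use of Jensen's inequality finishes the proof.

(c) For bounded $h$, the function $z\mapsto\mathbb E_\theta[h(y)\mid z]$ has derivatives $\mathbb E_\theta[hs_\theta\mid z]$ and $\mathbb E_\theta[h(s_\theta^2+\ell_\theta'')\mid z]$. By (a), both are bounded by $C\|h\|_\infty$. Write $x\cdot\beta=z^{(j)}+\xi_j\beta_j/\sqrt p$ and expand around $z^{(j)}$, which is independent of $\xi_j$. This gives the second claim, and also
$$\mathbb E_\vartheta[T(y)\xi_j]=\frac{\beta_j}{\sqrt p}\,\mathbb E\bar T'_\theta(z^{(j)})+O(1/p).$$
By the Wasserstein form of the Berry–Esseen theorem, the law of $z^{(j)}$ is within $O(p^{-1/2})$ of $N(0,|\beta|^2/p)$ in $W_1$. Since $\bar T'_\theta$ is Lipschitz, the first claim follows. ∎

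The next lemma is the second moment argument for random projections of Diaconis and Freedman [27].

**Lemma 5.** *Let $\nu$ be a random probability measure on $\mathbb R^m$ with mean $\bar a$, and let $a,a'$ be conditionally independent draws from it. Suppose that $|a|^2$ is uniformly integrable, and that in probability*
$$|a|^2\to t_0,\qquad a\cdot a'\to t_1,\qquad \|a\|_\infty\to0 .$$
*Let $\Xi$ be an independent $k\times m$ matrix of i.i.d. copies of $\xi$. Then $|\bar a|^2\to t_1$ and $\|\bar a\|_\infty\to0$ in probability. The conditional law of $\Xi(a-\bar a)$ given $(\nu,\Xi)$ converges weakly in probability to $N(0,(t_0-t_1)I_k)$.*

*Proof.* Taking conditional expectations gives $a\cdot\bar a\to t_1$, $|\bar a|^2\to t_1$ and $\|\bar a\|_\infty\to0$. Hence $|a-\bar a|^2\to t_0-t_1$ and $|a-a'|^2\to2(t_0-t_1)$.

Fix $u\in\mathbb R^k$, and let $\chi=\int e^{\mathrm iu\cdot\Xi(a-\bar a)}\nu(da)$. By Lindeberg's theorem,
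$$\mathbb E\chi\to e^{-(t_0-t_1)|u|^2/2},\qquad \mathbb E|\chi|^2=\mathbb Ee^{\mathrm iu\cdot\Xi(a-a')}\to e^{-(t_0-t_1)|u|^2}.$$
So $\chi$ converges in $L^2$ to the Gaussian characteristic function. ∎

**Lemma 6.** *The function $F$ is positive, bounded and nondecreasing, and*
$$I_{\rm out}(q)=\frac12\int_q^\rho F(t)\,dt.$$
*Hypothesis 3 fails for at most countably many $\delta$. When it holds, $\mathcal I$ is differentiable at $\delta$ and $\mathcal I'(\delta)=I_{\rm out}(q_\star)$.*

*Proof.* Let $\bar s_t=\mathbb E[s_{\theta_0}(y,z)\mid\omega_t,y]$. By the Markov property, $\bar s_t$ is a martingale in the filtration generated by $y$ and $(\omega_u)_{u\le t}$. So $F$ is nondecreasing, and it is bounded by Lemma 4(a). Also $F(0)>0$, because $\mathbb E[T(y)s_{\theta_0}(y,z)]=\kappa_{\theta_0}(\rho)>0$.

For fixed $y$, the process $D_t=\mathbb E[f_{\theta_0}(y\mid\omega_\rho)\mid\omega_t]$ is a bounded positive martingale under Wiener measure, with $dD_t=D_t\bar s_t\,d\omega_t$. Itô's formula gives
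$$\mathbb E\big[D_\rho\log(D_\rho/D_q)\big]=\frac12\int_q^\rho\mathbb E[D_t\bar s_t^2]\,dt .$$
Integrating over $y$ gives the formula for $I_{\rm out}$.

The function $\Phi_\delta$ is lower semicontinuous, so its minimum is attained. The function $\mathcal I$ is concave, being a minimum of affine functions of $\delta$, and each minimizer $q$ gives a supergradient $I_{\rm out}(q)$. Since $I_{\rm out}$ is strictly decreasing, two minimizers force a corner of $\mathcal I$. A concave function has at most countably many corners.

Finally, assume Hypothesis 3, and let $q'$ minimize $\Phi_{\delta'}$. The difference quotient of $\mathcal I$ between $\delta$ and $\delta'$ lies between $I_{\rm out}(q')$ and $I_{\rm out}(q_\star)$. As $\delta'\to\delta$, lower semicontinuity and uniqueness give $q'\to q_\star$. ∎
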